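# Compact manifolds with indefinite special holonomy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct compact real-analytic pseudo-Riemannian manifolds with holonomy group exactly Sp(2n,ℝ), SU(p,q), SL(n,ℝ), G₂\* and Spin(4,3), in all dimensions and signatures in which these groups occur. These are all the non-compact real forms of the Ricci-flat special holonomy groups except Sp(p,q). For every one of them except possibly Sp(4,ℝ), there are geodesically complete compact examples. All the split forms occur on tori, arbitrarily close to flat metrics. In particular, every complex torus of dimension 2n carries a hypersymplectic structure with full holonomy Sp(2n,ℝ).

## 1. Introduction

The Ricci-flat special holonomy groups on Berger's Riemannian list [Ber] are SU(n), Sp(n), G₂ and Spin(7). They occur on compact manifolds by the work of Yau [Y], Beauville [Bea] and Joyce [J]. The non-compact real forms of these representations are the following. All groups are taken connected.

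| Group | Representation | Geometry |
|---|---|---|
| SU(p,q), p,q ≥ 1 | ℂ^{p,q} | indefinite Calabi–Yau |
| SL(n,ℝ), n ≥ 2 | ℝⁿ ⊕ (ℝⁿ)\* | para-Calabi–Yau |
| Sp(2n,ℝ), n ≥ 1 | ℝ²ⁿ ⊗ ℝ² | hypersymplectic |
| G₂\* | ℝ^{4,3} | split G₂ |
| Spin(4,3) | ℝ^{4,4} | split Spin(7) |
| Sp(p,q), p,q ≥ 1 | ℍ^{p,q} | indefinite hyperkähler |

Metrics with these holonomy groups are Ricci-flat, and they exist locally [Br1, Br2]. The compact existence problem is not accessible to the Riemannian methods, which depend on positivity of the metric.

### Previous results

Hypersymplectic manifolds were introduced by Hitchin [H2]. Dancer and Swann [DS] studied toric hypersymplectic quotients. They obtained non-flat structures on ℝ⁴ⁿ, but found that the structure always degenerates on their compact quotients.

Kamada [Ka] proved that a compact hypersymplectic 4-manifold is a complex torus or a primary Kodaira surface. Non-flat examples of plane-wave type exist on Kodaira surfaces and on products of elliptic curves [Ka, Pe]. The question for other complex tori is recorded as open in [DW, §6.3]. In higher dimensions, compact hypersymplectic and neutral Calabi–Yau nilmanifolds were constructed in [FPPS, AD, LU].

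Fino and Luján [FL] gave invariant metrics with holonomy G₂\* on a compact nilmanifold. For the other groups in the table, I know of no earlier compact manifold shown to have the full group as its holonomy.

### New results

**Theorem A.** *Each of the following compact manifolds carries a real-analytic metric whose holonomy group is exactly the group shown.*

1. *SL(n,ℝ) on T²ⁿ, for every n ≥ 2.*
2. *G₂\* on T⁷, and Spin(4,3) on T⁸.*
3. *Sp(2n,ℝ) on T⁴ⁿ, for every n ≥ 1.*
4. *SU(p,q) on Σ × T^{2(p+q−1)}, for all p,q ≥ 1 with p+q ≥ 3. Here Σ is a closed surface depending on p and q.*

*The metrics in 1, 2 and 4 are geodesically complete. Those in 1, 2 and 3 can be chosen arbitrarily C^∞-close to a flat metric.*

The groups SU(1,1), SL(2,ℝ) and Sp(2,ℝ) are conjugate in O(2,2), so part 1 covers all three. By analyticity, every non-empty connected open subset of one of these manifolds already has the full holonomy group.

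**Theorem B.**

1. *Every complex torus of complex dimension 2n has a real-analytic hypersymplectic structure with holonomy Sp(2n,ℝ) whose complex structure I is the given one.*
2. *For n ≥ 3, the torus T⁴ⁿ has smooth, geodesically complete metrics with holonomy Sp(2n,ℝ).*

For n = 1, Theorem B(1) answers the question recorded in [DW]. For G₂\*, the new point compared with [FL] is that the metrics are complete deformations of a flat torus. By contrast, every Ricci-flat Riemannian metric on a torus is flat.

We do not realise Sp(p,q), and we do not settle completeness for Sp(4,ℝ). See §7.

### Method

A periodic plane wave on a flat torus has abelian holonomy, but the curvatures of several transverse waves can generate a whole simple Lie algebra. We construct exact periodic solutions which are, to first order, superpositions of such waves. For SU(p,q) we use a holomorphic version of the same construction.

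The local forms of our metrics come from known constructions:

- Sections 3 and 6 use real forms of the semi-flat ansatz of [GSVY].
- Section 4 was suggested by Baraglia's T⁴-invariant G₂-structures [Ba].
- Section 5 uses the para-c-map of [CMMS] and Plebański's second heavenly form [Pl].
- The complex manifolds of §6 are of the type introduced by Blanchard [Bl] and Calabi [Ca].

All formulas are verified directly below.

## 2. Tools

For columns a, b of 1-forms we write a∧b = Σ aᵢ∧bᵢ and a·b = Σ aᵢbᵢ, where juxtaposition is the symmetric product. We use the metric to identify 𝔰𝔬(V) with Λ²V\*.

### 2.1 Model structures

Let (e,f) be a coframe consisting of two columns of the same length k, and put

$$g=2\,e\cdot f,\qquad \omega=e\wedge f .$$

The stabiliser of (g,ω) is GL(k,ℝ). The 2-forms eⁱ∧fʲ correspond to the elementary matrices in its Lie algebra. Our groups are the identity components of the stabilisers of g and the following *defining forms*.

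**SL(n,ℝ).** Here k = n. The defining forms are ω, Ω₊ = e⁰∧…∧eⁿ⁻¹ and Ω₋ = f⁰∧…∧fⁿ⁻¹.

**Sp(2n,ℝ).** Here k = 2n. Split e = (e′,e″) and f = (f′,f″) into columns of length n. The defining forms are ω, σ₊ = e′∧e″ and σ₋ = f′∧f″. The complex structure I is the one for which

$$\sigma_+-\sigma_- -i\omega=(e'+if'')\wedge(e''-if')$$

has type (2,0).

**Spin(4,3).** Here k = 4, and the defining form is

$$\Phi=\tfrac12\omega^2+2(\Omega_++\Omega_-).$$

To identify the group, substitute e⁰ = −dz₀, f⁰ = −dz̄₀, and eʲ = dzⱼ, fʲ = dz̄ⱼ for j = 1,2,3. Then Φ becomes −4 times the Cayley form ½ω_K² + Re(dz₀∧…∧dz₃), where ω_K is the Kähler form of ℂ⁴. So the stabiliser algebra is a real form of 𝔰𝔭𝔦𝔫(7,ℂ). It contains 𝔰𝔩(4,ℝ), so it is the split form. The stabiliser in Spin(4,3) of a non-null vector has identity component G₂\*.

**SU(p,q).** Take a complex coframe ϑ₀,…,ϑₙ₋₁ and g = Σ ±|ϑⱼ|², with p plus signs and q minus signs. The defining forms are (i/2)Σ ±ϑⱼ∧ϑ̄ⱼ and ϑ₀∧…∧ϑₙ₋₁.

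**Lemma 1.** *For these four kinds of H-structure, if the defining forms are closed, then the structure is torsion-free. That is, the Levi-Civita connection form in an adapted coframe is 𝔥-valued.*

*Proof.* Let φⱼ be the defining forms. The tuple (dφⱼ) is the image of the intrinsic torsion under the linear map

$$V^*\otimes(\mathfrak{so}(V)/\mathfrak h)\to\bigoplus_j\Lambda^{\deg\varphi_j+1}V^*,\qquad \xi\otimes A\mapsto(\xi\wedge A\varphi_j)_j .$$

For SU(n), Sp(n) and Spin(7) this map is injective. This is the classical closed-forms criterion; see [Sa], [H1, Lemma 6.8] and [Fe]. Injectivity depends only on the complexified map, so it holds for every real form. ∎

### 2.2 Holonomy from a first variation

For a symmetric tensor h on flat space, the linearised curvature is, up to an overall sign convention,

$$\dot R(h)_{abcd}=\tfrac12(\partial_b\partial_ch_{ad}+\partial_a\partial_dh_{bc}-\partial_a\partial_ch_{bd}-\partial_b\partial_dh_{ac}).$$

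Let 𝒞(h) ⊂ Λ²V\* be the span of the 2-forms Ṙ(h)ₓ(X,Y), over all points x and vectors X, Y.

**Lemma 2.** *Let H be connected. Suppose a smooth family of coframes on ℝᴺ, constant at ε = 0, defines torsion-free H-structures with metrics g_ε. Put h = ∂_ε g_ε|_{ε=0}. Then 𝒞(h) ⊂ 𝔥.*

*If 𝒞(h) generates 𝔥, then for all small ε ≠ 0 the holonomy group of g_ε is H. The same holds on the quotient by any discrete group of translations preserving the coframe.*

*Proof.* Express everything in the given coframes. Let τ_ε ∈ H be parallel transport along the segment from 0 to x. The element

$$\varepsilon^{-1}\,\tau_\varepsilon^{-1}R^{\,\varepsilon}_x(X,Y)\,\tau_\varepsilon$$

belongs to the holonomy algebra of g_ε at 0, which is contained in 𝔥. As ε → 0, it tends to Ṙ(h)ₓ(X,Y).

If these limits generate 𝔥, then finitely many of them do. Generating 𝔥 is an open condition on a finite tuple in 𝔥, so the holonomy algebra is 𝔥 for small ε ≠ 0.

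On a quotient, the coframe is global and the connection form is 𝔥-valued. Hence the entire holonomy group lies in H, and therefore equals H. ∎

In all our applications the coordinates split into base coordinates ξₐ and fibre coordinates. The tensor h involves only the fibre differentials, and its coefficients depend only on ξ. For a constant fibre vector Y we then have

$$\dot R(h)(\partial_a,Y)=-\tfrac12\sum_c d\xi_c\wedge(\partial_a\partial_ch)(Y,\cdot).\tag{1}$$

In particular, let h = Σⱼ cos(kⱼ·ξ) Sⱼ be a finite sum, where the Sⱼ are constant and the kⱼ are non-zero and distinct up to sign. The cosines are linearly independent, so

$$(k_j\cdot d\xi)\wedge S_j(Y,\cdot)\in\mathcal C(h)\quad\text{for all } j \text{ and } Y.\tag{2}$$

### 2.3 Two elementary lemmas

**Lemma 3.** *Let x, y ∈ ℝᵐ, and let P, Q be symmetric matrices with 1−QP invertible. Put*

$$\alpha=dx+P\,dy,\qquad \beta=(1-QP)^{-1}(dy+Q\,dx).\tag{3}$$

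*Then (α,β) is a coframe on ℝ²ᵐ, and α∧β = dx∧dy. To first order in (P,Q),*

$$\alpha\cdot\beta=dx\cdot dy+dy\cdot P\,dy+dx\cdot Q\,dx .$$

*Proof.* We have β = dy + (1−QP)⁻¹Qα. The matrix (1−QP)⁻¹Q = Q(1−PQ)⁻¹ is symmetric. Hence α∧β = α∧dy = dx∧dy. The rest is immediate. ∎

**Lemma 4.** *A metric on a torus of the form*

$$2D(u,v)\,du\,dv+2\,ds\,dt+\sum G_{ij}(u,v,s,t)\,dz_i\,dz_j$$

*is geodesically complete. The same holds if the variables s, t are absent.*

*Proof.* The momenta conjugate to the zᵢ are conserved. Once they are fixed, the geodesic Hamiltonian is

$$D^{-1}p_up_v+p_sp_t+U(u,v,s,t),$$

with U smooth and periodic.

Work on a bounded time interval. The equations ṗₛ = −Uₛ and ṗₜ = −Uₜ show that pₛ and pₜ are bounded. Conservation of energy then bounds the product p_u p_v. Therefore

$$\dot p_u=-(D^{-1})_u\,p_up_v-U_u$$

is bounded, and likewise ṗ_v. The trajectory stays in a compact subset of the cotangent bundle, so it extends. ∎

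## 3. Holonomy SL(n,ℝ)

Let m = n−1, and use coordinates u, v ∈ ℝ and x, y ∈ ℝᵐ. Let P(u) and Q(v) be small, 2π-periodic, symmetric m×m matrices. Put D = det(1−QP). With α, β as in (3), define

$$e^0=du,\quad e^i=\alpha_i,\qquad f^0=D\,dv,\quad f^i=\beta_i .\tag{4}$$

This coframe descends to T²ⁿ. By Lemma 3,

$$\omega=D\,du\wedge dv+dx\wedge dy,$$

$$\Omega_+=du\wedge\bigwedge_i(dx+P(u)\,dy)_i,\qquad \Omega_-=dv\wedge\bigwedge_i(dy+Q(v)\,dx)_i .$$

All three forms are closed, so (4) defines a torsion-free SL(n,ℝ)-structure. Its metric 2D du dv + 2α·β is complete by Lemma 4.

Take P = ε cos u · Id and Q = ε cos v · Id. The first variation of the metric is

$$h=2\cos u\;dy\cdot dy+2\cos v\;dx\cdot dx .$$

By (2), 𝒞(h) contains du∧dyᵢ and dxᵢ∧dv for every i. These are the elementary matrices E₀ᵢ and Eᵢ₀, which generate 𝔰𝔩(n,ℝ). Lemma 2 now proves Theorem A(1). ∎

## 4. Holonomy G₂\* and Spin(4,3)

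We start from a curved structure of the form (4), and deform it in directions in which the equation dΦ = 0 is exactly linear.

### 4.1 The deformation

In (4) take n = 4, write s = x₃ and t = y₃, and choose

$$P=\varepsilon\cos u\,(E_{12}+E_{21}),\qquad Q=\varepsilon\cos v\,(E_{12}+E_{21}).$$

With δ = 1 − ε² cos u cos v, the coframe is

$$\begin{aligned}
e^0&=du,& f^0&=\delta^2dv,\\
e^1&=dx_1+\varepsilon\cos u\,dy_2,& f^1&=\delta^{-1}(dy_1+\varepsilon\cos v\,dx_2),\\
e^2&=dx_2+\varepsilon\cos u\,dy_1,& f^2&=\delta^{-1}(dy_2+\varepsilon\cos v\,dx_1),\\
e^3&=ds,& f^3&=dt .
\end{aligned}$$

Its 4-form Φ is closed by §3. The 2-form

$$\nu=e^1\wedge f^2=dx_1\wedge dy_2$$

is also closed.

Given functions ψ, B, C of (u,v,s,t), replace e² and f¹ by

$$\tilde e^2=e^2+\psi e^1+Bf^2,\qquad \tilde f^1=f^1+\delta^{-2}Ce^1+\psi f^2,\tag{5}$$

and keep the other six forms. The result is again a coframe. The forms ω, Ω₊, Ω₋ change by

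$$2\psi\,\nu,\qquad B\,du\wedge ds\wedge\nu,\qquad C\,dv\wedge dt\wedge\nu,$$

respectively. Since ν∧ν = 0 and ω∧ν = (δ²du∧dv + ds∧dt)∧ν, the new 4-form is

$$\tilde\Phi=\Phi+2\,\Xi\wedge\nu,$$

where

$$\Xi=\psi(\delta^2du\wedge dv+ds\wedge dt)+B\,du\wedge ds+C\,dv\wedge dt .$$

So the new Spin(4,3)-structure is torsion-free whenever dΞ = 0. Explicitly, this condition is

$$B_t=-\psi_u,\qquad C_s=\psi_v,\qquad B_v=\delta^2\psi_s,\qquad C_u=-\delta^2\psi_t .\tag{6}$$

### 4.2 Periodic solutions

**Lemma 5.** *For small ε there are a number μ > 0 and a real-analytic function χ(u,v), 2π-periodic in each variable, such that*

$$\chi_{uv}=\mu^2\delta^2\chi .$$

*They depend analytically on ε. At ε = 0 we have μ = 1 and χ = χ₀ := cos(u−v).*

*Proof.* Let 𝒜 be the Banach algebra of series Σ c_{jk} e^{i(ju+kv)} with real coefficients c_{jk} = c_{−j,−k} and finite norm Σ |c_{jk}| e^{|j|+|k|}. Its elements are real-analytic functions.

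The operator 𝓛 = ∂_u∂_v − 1 multiplies the (j,k) mode by −(jk+1). This integer vanishes only for (j,k) = ±(1,−1).

Let 𝒜₀ = {c_{1,−1} = 0}, so that 𝒜 = 𝒜₀ ⊕ ℝχ₀. Let 𝒟 = {φ ∈ 𝒜₀ : 𝓛φ ∈ 𝒜}, with norm ‖𝓛φ‖. Then 𝓛: 𝒟 → 𝒜₀ is an isomorphism, and the inclusion 𝒟 ⊂ 𝒜 is continuous.

The map

$$(\varphi,\mu,\varepsilon)\mapsto(\partial_u\partial_v-\mu^2\delta^2)(\chi_0+\varphi)$$

is a continuous polynomial map 𝒟×ℝ×ℝ → 𝒜 which vanishes at (0,1,0). Its derivative there with respect to (φ,μ) is (φ′,μ′) ↦ 𝓛φ′ − 2μ′χ₀, which is an isomorphism. The analytic implicit function theorem gives the result. ∎

For a finite set 𝓡 of positive integers, put θᵣ = μ(rs + t/r) and

$$\psi=\varepsilon\sum_{r\in\mathcal R}\chi\cos\theta_r,\qquad
B=-\varepsilon\sum_{r\in\mathcal R}\frac r\mu\,\chi_u\sin\theta_r,\qquad
C=\varepsilon\sum_{r\in\mathcal R}\frac1{\mu r}\,\chi_v\sin\theta_r .$$

The first two equations in (6) hold identically. The last two follow from Lemma 5.

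We use 𝓡 = {1} and 𝓡 = {1,2}. In both cases the coframe has period 2π in u, v and period 4π/μ in s, t, and its coefficients do not depend on the other four variables. We obtain real-analytic torsion-free Spin(4,3)-structures on T⁸. They are complete by Lemma 4, and they converge to a flat structure as ε → 0.

### 4.3 The holonomy

From now on eⁱ, fⁱ and θᵣ denote their values at ε = 0. By Lemma 3 and (5), the first variation of the metric is

$$h=4\cos u\,f^1f^2+4\cos v\,e^1e^2+2\big(\dot C\,(e^1)^2+2\dot\psi\,e^1f^2+\dot B\,(f^2)^2\big).$$

Put w = u−v. Each r ∈ 𝓡 contributes

$$\cos w\cos\theta_r\ \text{ to }\dot\psi,\qquad r\sin w\sin\theta_r\ \text{ to }\dot B,\qquad r^{-1}\sin w\sin\theta_r\ \text{ to }\dot C.$$

The last term of h therefore equals

$$\sum_{r\in\mathcal R}\frac1r\Big[\cos(w-\theta_r)\,(e^1+rf^2)^2-\cos(w+\theta_r)\,(e^1-rf^2)^2\Big].$$

Apply (2) with base coordinates u, v, s, t. The first two terms of h give e⁰∧fⁱ and eⁱ∧f⁰ for i = 1,2. These generate the algebra 𝔰𝔩(3,ℝ) on the indices 0,1,2. The remaining terms give

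$$\big(e^0-f^0\pm(re^3+r^{-1}f^3)\big)\wedge(e^1\mp rf^2)\in\mathcal C(h).$$

Averaging over the two signs, we find that 𝒞(h) contains

$$X_r=e^0\wedge e^1+f^2\wedge f^3+e^1\wedge f^0-r^2\,e^3\wedge f^2\qquad(r\in\mathcal R).$$

We use two standard facts.

- 𝔰𝔩(3,ℝ) is maximal in 𝔤₂\*. Indeed 𝔤₂\* = 𝔰𝔩(3,ℝ) ⊕ ℝ³ ⊕ (ℝ³)\*, and the bracket of either three-dimensional summand with itself is the other.
- 𝔤₂\* is maximal in 𝔰𝔭𝔦𝔫(4,3), since the quotient is its irreducible 7-dimensional module.

**The case 𝓡 = {1}.** The coefficients depend on s and t only through s+t, so Z = ∂ₛ − ∂ₜ is a Killing field. Its dual 1-form dt − ds is closed, so Z is parallel. It is non-null and has constant components in the coframe. Hence the connection form takes values in the stabiliser 𝔤₂\* of Z.

The algebra generated by 𝒞(h) lies in this 𝔤₂\*. It contains 𝔰𝔩(3,ℝ) and the element X₁ ∉ 𝔰𝔩(3,ℝ), so it equals 𝔤₂\*.

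The metric on ℝ⁸ is the product of the hyperplane {s = t} and the line ℝZ. Dividing by a lattice of periods in that hyperplane gives a metric product T⁷×ℝ. By Lemma 2 its holonomy is G₂\* for small ε ≠ 0. The factor T⁷ is therefore complete, of signature (4,3), and has holonomy G₂\*.

**The case 𝓡 = {1,2}.** The algebra generated by 𝒞(h) again contains 𝔰𝔩(3,ℝ) and X₁, and hence the same 𝔤₂\*. It also contains X₂. Since

$$\iota_ZX_r=(1-r^2)f^2,$$

the element X₂ does not lie in 𝔤₂\*. So 𝒞(h) generates 𝔰𝔭𝔦𝔫(4,3). By Lemma 2 the holonomy of T⁸ is Spin(4,3) for small ε ≠ 0.

This proves Theorem A(2). ∎

## 5. Holonomy Sp(2n,ℝ)

### 5.1 Analytic structures on every complex torus

Let u, v, x, y ∈ ℝⁿ. Let K(u) and L(v) be C²-small functions which are 2πℤⁿ-periodic. In (3) take P = Hess K and Q = Hess L, and put

$$e'=du,\qquad e''=\alpha,\qquad f'=(1-PQ)\,dv,\qquad f''=\beta .$$

Using Lemma 3 and (1−PQ)ᵀ = 1−QP, we get

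$$\begin{aligned}
\sigma_+&=du\wedge dx+d(\nabla K)\wedge dy,\\
\sigma_-&=dv\wedge dy+d(\nabla L)\wedge dx,\\
\omega&=du\wedge dv-d(\nabla K)\wedge d(\nabla L)+dx\wedge dy .
\end{aligned}$$

These forms are closed, so the structure is hypersymplectic.

Let 𝒦 ⊂ ℤⁿ consist of the standard basis vectors and the sums of two distinct ones. Take

$$K=-\varepsilon\sum_{k\in\mathcal K}\cos(k\cdot u),\qquad L=-\varepsilon\sum_{k\in\mathcal K}\cos(k\cdot v).$$

Then

$$h=2\sum_{k\in\mathcal K}\big[\cos(k\cdot u)\,(k\cdot dy)^2+\cos(k\cdot v)\,(k\cdot dx)^2\big].$$

By (2), 𝒞(h) contains (k·e′)∧(k·f″) and (k·e″)∧(k·f′). These correspond to the matrices

$$\begin{pmatrix}0&kk^T\\0&0\end{pmatrix},\qquad\begin{pmatrix}0&0\\kk^T&0\end{pmatrix}.$$

The matrices kkᵀ span the symmetric matrices, and the two off-diagonal blocks generate 𝔰𝔭(2n,ℝ). Lemma 2 proves Theorem A(3).

To identify I, put U = u − ∇L(v) and V = v − ∇K(u). For small ε, the map (u,v) ↦ (U,V) is an analytic diffeomorphism of ℝ²ⁿ commuting with translations by 2πℤ²ⁿ. Since du∧d(∇K) = dv∧d(∇L) = 0, we have

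$$\omega=dU\wedge dV+dx\wedge dy,\qquad \sigma_+-\sigma_-=dU\wedge dx-dV\wedge dy .$$

Hence

$$\sigma_+-\sigma_--i\omega=-i\,d(U+iy)\wedge d(V+ix).$$

So z = (U+iy, V+ix) identifies (ℝ⁴ⁿ, I) with ℂ²ⁿ. Every translation z ↦ z+λ with Re λ ∈ 2πℤ²ⁿ is also a translation in (u,v,x,y), and preserves the coframe.

Now let E/Λ be any complex torus of dimension 2n. The complex-linear forms ℓ on E with Re ℓ(Λ) ⊂ 2πℤ form a lattice in E\*, so they contain a complex basis. Use such a basis as the coordinates z. The structure then descends to E/Λ, and has holonomy Sp(2n,ℝ) by Lemma 2. This proves Theorem B(1). ∎

*Remark.* On T⁴ⁿ, translation in x is a Tⁿ-action preserving the three symplectic forms, as in [DS]. Here, however, the moment map is multivalued. This is unavoidable on a compact manifold: a single-valued complex moment map would be I-holomorphic, and hence constant.

### 5.2 Complete structures for n ≥ 3

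Use coordinates θ = (q₁,…,qₙ,r₁,…,rₙ) and z ∈ ℝ²ⁿ, all modulo 1. Let J be the standard symplectic matrix, so that σ₊ = ½ e∧Je and σ₋ = ½ f∧Jf. For a function W(θ) with Hessian W″, put

$$A=\varepsilon JW''J^T,\qquad e=d\theta+A\,dz,\qquad f=dz .$$

Then ω = dθ∧dz and σ₋ are closed, and

$$\sigma_+=\tfrac12\,d\theta\wedge J\,d\theta+\varepsilon\,d(\nabla W)\wedge J\,dz+\tfrac12\,dz\wedge AJA\,dz .$$

So the structure is hypersymplectic provided that

$$W''JW''=0.\tag{7}$$

**The potential.** Let I₀ = {q₁,…,qₙ}. For 1 ≤ j ≤ n, let Iⱼ be obtained from I₀ by replacing qⱼ with rⱼ. Choose non-zero smooth functions b₀,…,bₙ on ℝ/ℤ with pairwise disjoint supports inside (0,1). Set

$$W_j=\prod_{\xi\in I_j}b_j(\xi),\qquad W=\sum_{j=0}^nW_j .$$

Each Iⱼ contains exactly one coordinate from each conjugate pair, so each Wⱼ satisfies (7). Because n ≥ 3, any two of the sets Iⱼ share a coordinate. Hence the Wⱼ have pairwise disjoint supports, and W satisfies (7).

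**Holonomy.** With z̃ = Jᵀz we have h = 2Σ W_{ab} dz̃ₐ dz̃_b. By (1), 𝒞(h) contains all values of

$$\sum_{c,d}W_{abcd}\,d\theta_c\wedge d\tilde z_d .$$

Identify 𝔰𝔭(2n,ℝ) with the quadratic polynomials in θ under the Poisson bracket. Up to a common factor, these elements become Σ W_{abcd} θ_c θ_d.

The values on the support of Wⱼ span all quadratic polynomials in the variables Iⱼ. Otherwise, a non-zero constant-coefficient differential operator would annihilate the compactly supported function Π bⱼ(ξ) on ℝⁿ. Taking Fourier transforms shows that this is impossible.

So 𝒞(h) contains all qᵢqⱼ and all rⱼ². Their brackets give all qᵢrⱼ, and then all rᵢrⱼ. By Lemma 2 the holonomy is Sp(2n,ℝ) for small ε ≠ 0.

**Completeness.** Let p and π be the momenta conjugate to θ and z. The geodesic Hamiltonian is

$$p\cdot\pi-p\cdot A(\theta)\,p ,$$

and π is conserved. Outside the supports of the Wⱼ we have θ̇ = π.

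Let d > 0 be the least Euclidean distance between two of these supports. Travelling from one support to another takes time at least d/|π|, and is impossible if π = 0. So a geodesic defined on [0,T), with T finite, meets at most one support during some final interval [T′,T). On that interval it solves Hamilton's equations with W replaced by a single Wⱼ.

For that Hamiltonian, the momenta conjugate to the coordinates outside Iⱼ are conserved. They are also the only momenta occurring in p·Ap. Hence ṗ is bounded on [T′,T), and the geodesic extends past T. This proves Theorem B(2). ∎

## 6. Holonomy SU(p,q)

Let n = p+q ≥ 3. Changing the sign of the metric if necessary, assume p ≥ 2. Put a = p−1, b = q and m = a+b, so that a, b ≥ 1. Let T = ℂᵐ/ℤ[i]ᵐ, with Kähler form ω_T = (i/2) dz∧dz̄.

### 6.1 The structure

Let Gr be the Grassmannian of a-planes A ⊂ ℂᵐ. Let A° be the annihilator of A for the bilinear form Σ ξⱼηⱼ. The spaces

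$$\mathcal F_A=\{\xi\cdot dz:\xi\in A\}\oplus\{\eta\cdot d\bar z:\eta\in A^\circ\}$$

form a holomorphic bundle 𝓕 over Gr, whose fibres consist of constant complex 1-forms on T. Since A° ≅ (ℂᵐ/A)\*, we have det 𝓕 ≅ 𝒪(−2).

Put N = ab+1. Let X(w) be an a×b matrix whose entries, in some order, are the monomials

$$w^N,\ w^{N+1},\ \dots,\ w^{2N-2}.$$

The row space of (Id, X(w)) defines a non-constant map ℙ¹ → Gr, of some degree d ≥ 1.

Let π: Σ → ℙ¹ be the hyperelliptic curve y² = w^{4d+4} − 1. It has genus 2d+1, so K_Σ ≅ π\*𝒪(2d). It is unramified over w = 0. If γ: Σ → Gr is the composite map, then K_Σ ⊗ γ\*det 𝓕 is trivial.

Choose a nowhere-vanishing holomorphic section Ω of this bundle, and regard it as a complex n-form on M = Σ×T. Locally Ω = dζ∧Θ(ζ), where ζ is a holomorphic coordinate on Σ and Θ is a holomorphic family of constant m-forms on T. Hence dΩ = 0.

Locally on Σ, choose unitary bases ξ₁,…,ξₐ of A and η₁,…,η_b of A°, and put

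$$\vartheta_i=\xi_i\cdot dz,\qquad\vartheta_{a+j}=\eta_j\cdot d\bar z .$$

The vectors ξᵢ and η̄ⱼ together form a unitary basis of ℂᵐ. Therefore

$$\omega_T=\frac i2\Big(\sum_{1\le l\le a}\vartheta_l\wedge\bar\vartheta_l-\sum_{l>a}\vartheta_l\wedge\bar\vartheta_l\Big).$$

Write Ω = ϑ₀∧ϑ₁∧…∧ϑₘ, where ϑ₀ is a nowhere-vanishing local (1,0)-form on Σ. A change of unitary bases multiplies ϑ₀ by a function of modulus one. So

$$\omega=\tfrac i2\,\vartheta_0\wedge\bar\vartheta_0+\omega_T$$

is globally defined. It is closed, being the sum of ω_T and an area form on Σ.

By Lemma 1, (ω,Ω) is a torsion-free SU(p,q)-structure on M. Its metric

$$g=\sum_{0\le l\le a}|\vartheta_l|^2-\sum_{l>a}|\vartheta_l|^2$$

is real-analytic, and its holonomy group is contained in SU(p,q).

### 6.2 Completeness

The momenta along T are conserved. Once they are fixed, the geodesic Hamiltonian is the kinetic energy of the Riemannian metric |ϑ₀|² on Σ plus a smooth function on Σ. Conservation of energy bounds the remaining momenta, so g is complete.

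### 6.3 The holonomy

Work at a point o ∈ M lying over w = 0. Split z = (z′,z″) ∈ ℂᵃ×ℂᵇ. Near o, a holomorphic frame of γ\*𝓕 is

$$\theta'=dz'+X\,dz'',\qquad \theta''=d\bar z''-X^Td\bar z' .$$

This frame is unitary up to an error O(|X|²).

Choose the coordinate ζ, vanishing at o, so that Ω is the wedge product of dζ with this frame. Since π is unramified there, the entries of X vanish in ζ to the distinct orders N,…,2N−2. By triangularity, the derivatives X⁽ᵏ⁾(0) with respect to ζ, for N ≤ k ≤ 2N−2, form a basis of the a×b matrices.

Put Z = (Z′,Z″) = (z′, z̄″). Expanding the metric gives

$$g=|d\zeta|^2+|dZ'|^2-|dZ''|^2+h+O(|\zeta|^{2N}),$$

where

$$h=4\operatorname{Re}\sum_{i,j}X_{ij}(\zeta)\,d\bar Z'_i\,d\bar Z''_j .$$

Here h = O(|ζ|ᴺ), so the Christoffel symbols are O(|ζ|^{N−1}), and the curvature is R = Ṙ(h) + O(|ζ|^{2N−2}). Consequently

$$\nabla^jR=\partial^j\dot R(h)\quad\text{at } o,\qquad 0\le j\le 2N-3 .$$

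The values of R and of its covariant derivatives belong to the holonomy algebra 𝔥𝔬𝔩 [KN, Ch. III, §9]. Apply (1), extended complex-linearly, and use $\partial_\zeta\partial_{\bar\zeta}h=0$. We find that 𝔥𝔬𝔩⊗ℂ contains

$$d\zeta\wedge\iota_Y\sum_{i,j}X^{(k)}_{ij}(0)\,d\bar Z'_i\,d\bar Z''_j$$

for all complex fibre vectors Y and all N ≤ k ≤ 2N−2.

Since the X⁽ᵏ⁾(0) span all matrices, 𝔥𝔬𝔩⊗ℂ contains dζ∧dZ̄ₗ for every l. It also contains the conjugates dζ̄∧dZₗ. In Λ^{1,1} = 𝔤𝔩(n,ℂ) these are, up to sign, the elementary matrices E₀ₗ and Eₗ₀, which generate 𝔰𝔩(n,ℂ).

Thus 𝔥𝔬𝔩 = 𝔰𝔲(p,q). Since SU(p,q) is connected, it is the holonomy group. This proves Theorem A(4). ∎

## 7. What remains open

The analogue of Theorem B(1) for Sp(p,q) is false. The Levi-Civita connection of an indefinite hyperkähler metric is the Obata connection of its hypercomplex structure, and on a complex torus that connection is flat [PV]. Compact manifolds with holonomy Sp(p,q), if they exist, therefore need a different construction.

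Two further questions are left open here. The first is whether Sp(4,ℝ) is the holonomy group of a complete compact manifold. The second is whether any group in Theorem A occurs on a simply connected compact manifold, since all our examples are aspherical.
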